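# Constant-Factor Approximations for Directed Orienteering and for Asymmetric TSP with Many Paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give the first polynomial-time constant-factor approximations for three routing problems in directed graphs: orienteering, the k-tour problem, and covering all vertices by exactly k walks from s to t, where k is part of the input. The best previous factors were O(log n), O(log n) and O(k). The first two results follow from a Lagrangian-multiplier-preserving algorithm for prize-collecting ATSP. The third shows that the standard relaxation has constant integrality gap, which answers a question of Christalla and Traub.

## 1. Introduction

The asymmetric traveling salesman problem (ATSP) has a constant-factor approximation relative to the Held–Karp relaxation [STV20]. Transferring this result to other routing problems is difficult when the rounding must preserve something besides connectivity, such as the number of vehicles or the extent to which vertices are visited. We show that each of these can be preserved exactly, at a constant-factor loss in cost.

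Each problem below is posed on an n-vertex digraph with nonnegative arc costs c.

- **Directed orienteering.** Given vertices s and t, a budget B and nonnegative vertex prizes, find an s–t walk of cost at most B that collects the maximum prize.
- **Directed k-tour.** Find a cheapest closed walk through a given root that visits at least k distinct vertices.
- **k-path ATSP.** Find k walks from s to t of minimum total cost that together visit every vertex. This is called k-ATSPP in [Fri13] and Asymmetric Single-Source/Single-Sink Multi-Path TSP in [CT26].

### Previous results

For directed orienteering, Chekuri, Korula and Pál [CKP12] obtained the factor O(log² OPT), and Nagarajan and Ravi [NR11] obtained O(log² n / log log n). Bateni and Chuzhoy [BC13] obtained O(log² n / log log n) for the k-tour problem. The last two bounds contain the ATSP integrality gap as a factor, so they become O(log n) with [STV20]. The quasi-polynomial algorithm for orienteering [CP05] also has a logarithmic guarantee. A constant factor for directed orienteering is Open Problem 17.9 in the book of Traub and Vygen [TV25]; see also [Roh26].

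For k-path ATSP, the factor O(k² log n) of [FSS13] was improved to O(k log n) by Friggstad [Fri13] and to O(k) by Christalla and Traub [CT26]. The latter also obtain the factor O(1/ε) using (1+ε)k walks. Their Open Question 4.2 asks whether the integrality gap is constant. For *fixed* k, Li [Li26] reduces the problem to ATSP with arbitrarily small loss, even for prescribed terminal pairs. The exponent of that running time depends on k.

### New results

Write $d_x(U)=x(\delta^-(U))$ for the flow entering a vertex set U. For a walk W, the cost $c(W)$ counts arcs with multiplicity, while the prize $\pi(W)$ counts each visited vertex once.

Let α be the guarantee of a polynomial-time ATSP algorithm relative to the Held–Karp relaxation. One may take α = 15 [Vyg26]; see also [TV22, HY26]. Put
$$\beta=68\alpha+112 .$$

**Theorem 1.** Given a digraph $(V,E)$, costs $c\ge0$, prizes $\pi\ge 0$ and a root r, one can find in polynomial time a closed walk W through r such that $\pi(W)-c(W)$ is at least
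$$\max\Big\{\sum_v\pi_vz_v-\beta c(x)\ :\ x\ge0\text{ a circulation},\ z\in[0,1]^V,\ d_x(U)\ge z_v\ \ (v\in U\subseteq V\setminus\{r\})\Big\}.\tag{PC}$$

After rescaling the prizes, this is a Lagrangian-multiplier-preserving β-approximation for prize-collecting ATSP.

**Theorem 2.** Directed orienteering has a polynomial-time 5β-approximation. The directed k-tour problem has a polynomial-time (2β+4)-approximation.

**Theorem 3.** There is an absolute constant C with the following property. Let k be a positive integer, and let x be an s–t flow of value k with $d_x(U)\ge1$ for all nonempty $U\subseteq V\setminus\{s,t\}$. Then one can find in polynomial time exactly k walks from s to t that visit every vertex and have total cost at most $C\,c(x)$.

Thus k-path ATSP has a C-approximation and integrality gap at most C. We have not optimized the constants, and C is very large.

As one application, regret is itself a directed metric [FS14]. Theorem 3 therefore approximates the minimum total regret of k rooted paths within O(1), and hence the minimum maximum regret within O(k). The bounds in [FS14] for maximum regret are O(k²) in symmetric metrics and O(k² log n) in asymmetric ones.

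### Cited tools

Besides standard facts about linear programming and network flows, we use three results.

**(T1) Splitting off** [Fra89, Jac88]. In an Eulerian directed multigraph, the arcs at a vertex v can be paired, and each pair $(u,v),(v,w)$ replaced by $(u,w)$, so that the arc-connectivity between any two other vertices is preserved. This takes polynomial time, also for multiplicities given in binary.

**(T2) Tours on a subset.** Let x be a circulation and let $o\in R\subseteq V$. Suppose $d_x(X)\ge1$ whenever X meets R and avoids o. Then a closed walk through R of cost at most $\alpha c(x)$ can be found in polynomial time. This follows from (T1) by running the ATSP algorithm on the metric closure of R.

**(T3) Degree-preserving rounding** [CT26, Theorem 3.2]. Fix a set T of depots and nonnegative costs. Let x be a *minimum-cost* circulation subject to $d_x(U)\ge1$ for all nonempty $U\subseteq V\setminus T$. Then one can find in polynomial time an integral circulation F on the support of x that satisfies the same constraints, costs at most $15c(x)$, and has $\lfloor d_x(v)\rfloor\le d_F(v)\le\lceil d_x(v)\rceil$ for all $v\in T$.

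Theorems 1 and 2 do not use (T3). Section 4 is independent of Sections 2 and 3.

## 2. Proof of Theorem 1

The logarithmic loss in earlier algorithms comes from the many scales among the values $z_v$. Our main idea is that prize can be moved from a vertex with small z to one with larger z whenever a cheap closed walk contains both. Such a move increases the value of (PC). When no move is available, the small scales contribute little to the cost of touring the large ones.

### 2.1 Moving prizes

Fix an optimal solution $(x,z)$ of (PC) with $z_r=1$. Call a vertex u *eligible* if $u=r$, or if $z_u>0$ and $\pi_u>0$. A closed walk T through an eligible vertex u is *improving* if
$$X=\{v\in V(T):z_v\le z_u/2\}\quad\text{satisfies}\quad \pi(X)>2c(T).$$
Note that $u,r\notin X$. Given such a walk, define π′ by setting the prizes on X to zero and adding $\pi(X)-c(T)$ to the prize of u. This move has three properties.

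1. The value of (PC) does not decrease, because the objective at $(x,z)$ grows by at least $z_u(\pi(X)/2-c(T))>0$.
2. Any closed walk W′ through r yields a closed walk W through r with $\pi(W)-c(W)\ge\pi'(W')-c(W')$. Insert T if W′ visits u, and take $W=W'$ otherwise.
3. The number of non-root vertices with positive prize decreases.

So whenever we find an improving walk, we may restart with π′. There are at most n restarts. All numbers keep polynomial size, since the total prize does not increase and no new denominators arise.

The construction below examines polynomially many closed walks. It suffices to prove the theorem **assuming that none of them is improving**.

### 2.2 A laminar dual solution

Let G be the component of the support of x that contains r, and let Ω be its vertex set. It is strongly connected and contains every v with $z_v>0$. The next lemma adapts the strongly laminar duals of [STV20, TV22] to (PC).

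**Lemma 4.** One can compute a laminar family $\mathcal L$ of subsets of $\Omega\setminus\{r\}$, numbers $y_{L,v}\ge0$ for $v\in L\in\mathcal L$, and numbers $\sigma_v\ge0$ with the following properties. Each $G[L]$ is strongly connected, each $y_L:=\sum_vy_{L,v}$ is positive, and:

- **(L1)** Every closed walk W in G has $c(W)=\sum_L y_L\,d_W(L)$.
- **(L2)** If $y_{L,v}>0$, then $z_v=d_x(L)>0$. We then call v an *owner* of L.
- **(L3)** If $z_v>0$, then $\pi_v=\sigma_v+\beta\sum_Ly_{L,v}$.
- **(L4)** If $\sigma_v>0$, then $z_v=1$. Moreover, $\sum_v\sigma_v$ is the value of (PC).

*Proof.* Write $d_x(U)=\frac12x(\delta(U))$, where $\delta(U)$ contains the arcs crossing U in either direction. The dual of (PC) minimizes $\sum_v\sigma_v$ over $\sigma,y\ge0$ and potentials a, subject to
$$\sigma_v+\beta\sum_{U\ni v}y_{U,v}\ge\pi_v\quad(v\in V),\qquad a_w-a_u+\tfrac12\sum_{U:\,e\in\delta(U)}y_U\le c(e)\quad(e=(u,w)\in E).$$
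Among its optimal solutions, choose one minimizing $\sum_Uy_U|U|(n-|U|)$. Since $|U|(n-|U|)$ is the cut function of the complete graph, the separation problem for the dual of this secondary LP is a minimum cut problem. The ellipsoid method therefore finds such a solution, with polynomial support, in polynomial time.

The support is laminar. Suppose $y_{U,u},y_{U',u'}>0$, where U and U′ intersect and neither contains the other. Move a small equal weight from these two pairs to

- $(U\cap U',u)$ and $(U\cup U',u')$ if $u\in U'$, and symmetrically if $u'\in U$;
- $(U\setminus U',u)$ and $(U'\setminus U,u')$ otherwise.

This preserves every sum $\sum_Uy_{U,v}$ and increases the load on no arc. It strictly decreases the secondary objective, a contradiction.

Discard the sets with $d_x(U)=0$. Complementary slackness gives (L1)–(L4).

It remains to obtain strong connectivity. Work in the support of x, and let v own U. Let R be the set of vertices that can reach v within U, and let $S\subseteq R$ be the strong component of v within U.

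We have $\delta^-(R)\subseteq\delta^-(U)$ and $d_x(R)\ge z_v=d_x(U)$, so these arc sets are equal. Likewise $\delta^+(S)\subseteq\delta^+(R)$ and $d_x(S)\ge z_v=d_x(R)$, so these are equal too. Hence $d_f(S)=d_f(U)$ for every circulation f on the support.

Replace each pair $(U,v)$ by $(S,v)$, adding the weights of coinciding pairs. This preserves (L1)–(L4). The strong components of the members of a laminar family again form a laminar family. ∎

Put $z(L)=d_x(L)$. Add Ω to $\mathcal L$ as a top set, with $y_\Omega=0$, $z(\Omega)=1$ and owner r. Every $L\in\mathcal L$ has an eligible owner v with $z_v=z(L)$, and every $w\in L$ has $z_w\le z(L)$. In particular, $L\subseteq L'$ implies $z(L)\le z(L')$.

### 2.3 Tours that pay for themselves

For $U\in\mathcal L$ and $\theta>0$, define
$$Y_U(\theta)=\sum_{L\subseteq U,\ z(L)\ge\theta}y_L .$$
Choose $\theta_U\in(0,z(U)]$ maximizing $\theta^2Y_U(\theta)$. The maximum is attained at one of the values $z(L)$. Put $g(U)=Y_U(\theta_U)$. Then
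$$Y_U(\theta)\le(\theta_U/\theta)^2g(U)\qquad\text{for all }\theta>0.\tag{1}$$

The *terminals* of U are the eligible vertices $v\in U$ with $z_v\ge\theta_U$. Denote their set by $R_U$. It contains the owners of U and of every set counted in $g(U)$. By (L3),
$$\pi(R_U)\ge\sigma(R_U)+\beta g(U).\tag{2}$$

For a walk P in $G[U]$, let
$$\ell_U(P)=\sum_{L\subseteq U}y_L\cdot(\text{number of maximal subwalks of }P\text{ inside }L).$$
Let $\Delta(U)$ be the maximum, over $p,q\in U$, of the minimum of $\ell_U(P)$ over p–q walks P in $G[U]$. Minimizing walks are found by shortest-path computations.

**Proposition 5.** Let $\kappa=34\alpha$, so that $\beta=2\kappa+112$. For every $U\in\mathcal L$:

- **(a)** $\Delta(U)\le8(\theta_U/z(U))^2g(U)\le 8g(U)$.
- **(b)** One can find a closed walk $T_U$ in $G[U]$ that visits $R_U$ and costs at most $\kappa g(U)$.

Theorem 1 follows. Indeed, $R_\Omega$ contains r and every v with $\sigma_v>0$, so (2) gives
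$$\pi(T_\Omega)-c(T_\Omega)\ge\sum_v\sigma_v+(\beta-\kappa)g(\Omega).$$
By (L4), this is at least the value of (PC).

*Proof of Proposition 5.* We use induction. Assume the statement for all members of $\mathcal L$ properly contained in U.

**Contraction and lifting.** Fix $0<\tau\le z(U)/2$. Call a member $L\subseteq U$ of $\mathcal L$ *high* if $z(L)\ge\tau$, and *low* otherwise. Let $G_\tau$ arise from $G[U]$ by contracting the maximal low sets. No high set lies inside a low set, so every high set is a union of nodes of $G_\tau$. For an arc e of $G[U]$, put
$$h(e)=\sum_{L\text{ high},\ e\in\delta^-(L)}y_L .$$

Let W be a closed walk in $G_\tau$ through an uncontracted vertex. We lift W to $G[U]$ by inserting an $\ell_L$-shortest walk at each visit to a contracted node L. By (L1), the lifted walk costs at most
$$h(W)+\sum_{\text{visits of }W\text{ to contracted nodes }L}\Delta(L).\tag{3}$$
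Write $g(W)$ for the sum of $g(L)$ over the *distinct* contracted nodes on W.

**Charging claim.** *If W visits each node at most three times and contains an eligible vertex u with $z_u\ge2\tau$, then $g(W)\le h(W)/24$.*

To prove this, lift W. For each contracted node L on W, route one of the visits through a vertex of $T_L$, at an extra cost of at most $\Delta(L)$, and insert $T_L$ there. By (3) and the induction hypothesis, the resulting closed walk T satisfies
$$c(T)\le h(W)+(32+\kappa)g(W).$$
The inserted tours lie in disjoint low sets. Their vertices have $z_v<\tau\le z_u/2$, and by (2) their total prize is at least $\beta g(W)$. Since T is not improving,
$$\beta g(W)\le2h(W)+(64+2\kappa)g(W).$$
As $\beta-64-2\kappa=48$, the claim follows.

Let o be an owner of U.

**Proof of (a).** Take $\tau=z(U)/2$ and $Y=Y_U(\tau)$.

Any two nodes of $G_\tau$ are joined by a simple path that meets each high set in at most one contiguous subpath. These are the "nice paths" of [TV22]. To construct one, start with any path and process the high sets in order of decreasing size. For each, replace the part between the first and last visit to the set by a path inside the set. Finally delete cycles.

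Given $p,q\in U$, join their nodes and o by nice paths $p\to q\to o\to p$. The resulting closed walk W visits each node at most three times and has $h(W)\le3Y$. Since $z_o=2\tau$, the claim gives $g(W)\le Y/8$.

Lifting the first of the three paths gives a p–q walk P with
$$\ell_U(P)\le Y+8g(W)\le2Y.$$
Now (1), at $\theta=z(U)/2$, proves (a).

**Proof of (b).** Write $\theta=\theta_U$ and $g=g(U)$, and take $\tau=\theta/2$. No terminal is contracted in $G_\tau$. If $R_U=\{o\}$, the trivial walk suffices, so assume otherwise.

Restrict x to the arcs inside U. For each arc e entering U, add $x_e$ units along an $\ell_U$-shortest walk from o to its head. For each arc e leaving U, add $x_e$ units along such a walk from its tail to o. The result is a circulation x′ in $G[U]$. If $X\subseteq U\setminus\{o\}$ contains a terminal, then $d_{x'}(X)\ge d_x(X)\ge\theta$.

By (1),
$$\sum_{L\text{ high}}y_Lz(L)=\tau Y_U(\tau)+\int_\tau^\infty Y_U(t)\,dt\le\frac{2\theta^2g}{\tau}=4\theta g .$$
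By (a), the added walks have total h-cost at most $2z(U)\Delta(U)\le16\theta g$. Thus $h(x'/\theta)\le20g$. Apply (T2) with costs h, and then contract. This gives a closed walk F in $G_\tau$ through all terminals, with $h(F)\le20\alpha g$.

The walk F may visit a contracted node many times, so we prune it and decompose it. Choose in F an out-arborescence B, rooted at o, that contains all terminals and whose leaves are terminals. Delete directed cycles from the multiset $F-B$ until an acyclic multiset A remains.

Then $F'=A+B$ is Eulerian. It is also connected, because each of its nontrivial components contains a cycle and therefore an arc of B.

Place B and A on two separate copies of the node set, called layers 1 and 2. At each leaf v of B, add one arc from $(v,1)$ to $(v,2)$. At each other node v of B, add $\deg_B^+(v)-\deg_B^-(v)\ge0$ arcs from $(v,2)$ to $(v,1)$. The resulting digraph is Eulerian, so it decomposes into simple cycles.

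Both layers are acyclic. Hence each of these cycles passes from layer 1 to layer 2, which is possible only at a terminal. Projecting back decomposes F′ into closed walks $W_i$, each of which contains a terminal and visits every node at most twice.

Terminals are eligible and have $z_v\ge2\tau$, so the claim applies to every $W_i$. Let $T_U$ be the lift of an Euler tour of F′. By (3),
$$c(T_U)\le h(F')+\sum_i16\,g(W_i)\le\tfrac53h(F')\le\tfrac{100}3\alpha g\le\kappa g .$$

For each U, the proof examines polynomially many walks, each of polynomial length. This completes the proof of Proposition 5 and of Theorem 1. ∎

## 3. Proof of Theorem 2

Every closed walk $W^*$ through r gives a feasible point of (PC). The walk W of Theorem 1 therefore satisfies
$$\pi(W)-c(W)\ge\pi(W^*)-\beta c(W^*).\tag{4}$$
The two reductions below use known ideas. We include them for completeness.

### 3.1 Orienteering

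We use path excess [BCK+07, BBCM04], the regret metric [FS14], and cost-to-prize ratios [NR11].

Let OPT > 0 be the optimal prize. Split an optimal walk at a vertex m so that both parts, each including m, have prize at least OPT/2. The *excess* of a u–v walk is its cost minus $\operatorname{dist}(u,v)$. One of the two parts, say P from u to v, has excess at most
$$\varepsilon=\tfrac12\big(B-\operatorname{dist}(s,m)-\operatorname{dist}(m,t)\big).$$
We try every m and both parts. Any u–v walk of excess at most 2ε extends to a feasible solution by using a shortest path for the other part.

Define
$$V'=\{w:\operatorname{dist}(u,w)+\operatorname{dist}(w,v)\le\operatorname{dist}(u,v)+\varepsilon\},$$
$$c'(a,b)=\operatorname{dist}(u,a)+\operatorname{dist}(a,b)-\operatorname{dist}(u,b)\ge0 .$$
Then P lies in V′ and $c'(P)\le\varepsilon$. Conversely, let Q be an a–b walk on V′ with $c'(Q)\le\varepsilon$. Adding shortest paths from u to a and from b to v gives a u–v walk of cost
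$$c'(Q)+\operatorname{dist}(u,b)+\operatorname{dist}(b,v)\le\operatorname{dist}(u,v)+2\varepsilon .$$
It therefore suffices to find such a Q with large prize.

Build a digraph on V′ from the pairs with $c'\le\varepsilon$, with costs $\hat c=c'/\varepsilon$ (or $\hat c=0$ if ε = 0). Add a root r of prize 0, with arcs $(r,a)$ of cost 0 and $(a,r)$ of cost 1 for all $a\in V'$. The walk P gives a closed walk through r of cost at most 2.

Choose $\lambda\in(4\beta/\mathrm{OPT},\,5\beta/\mathrm{OPT}]$. It suffices to try O(log n) values, since OPT is within a factor n of the largest prize of a vertex on a feasible walk. By (4) with prizes λπ, we obtain W with $\lambda\pi(W)>\hat c(W)$.

Remove r from W. A remaining walk of cost L can be cut greedily into at most L+1 pieces, each of cost at most 1. Since each return to r costs 1, there are at most $\hat c(W)$ pieces in total. One piece therefore has prize more than $1/\lambda\ge\mathrm{OPT}/(5\beta)$. Take it as Q. ∎

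### 3.2 The k-tour problem

We follow the Lagrangian method for k-MST [Gar96, CRW04]. Assume $k\ge2$ and pass to the metric closure. Guess the largest round-trip distance Λ between r and a vertex of an optimal tour, and delete all vertices with a larger round-trip distance. Then $\Lambda\le\mathrm{OPT}\le n\Lambda$. The case Λ = 0 is trivial.

Give every vertex prize λ, and let $|W|$ be the number of distinct vertices of W. By (4), we obtain a walk with
$$c(W)\le\beta\,\mathrm{OPT}+\lambda(|W|-k).$$
At λ = 0 the trivial walk satisfies this inequality. At $\lambda=2\beta n\Lambda$ the inequality forces $|W|\ge k$. Bisection gives walks $W_1,W_2$ with $k_1<k\le k_2$ vertices, for multipliers that differ by at most Λ/n.

Define μ by $(1-\mu)k_1+\mu k_2=k$. Combining the two inequalities gives
$$(1-\mu)c(W_1)+\mu c(W_2)\le(\beta+1)\mathrm{OPT}.$$
If $\mu\ge\frac12$, return $W_2$, which costs at most $(2\beta+2)\mathrm{OPT}$.

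Otherwise, shortcut $W_2$ to a cycle on its vertices outside $W_1$. There are at least $k_2-k_1$ of them. By averaging, some segment with $k-k_1=\mu(k_2-k_1)$ vertices costs at most $\mu c(W_2)$. Join both its ends to r and append it to $W_1$. The total cost is at most
$$c(W_1)+\mu c(W_2)+2\Lambda\le(2\beta+4)\mathrm{OPT}.\qquad∎$$

## 4. Proof of Theorem 3

Add a new source and a new sink, joined to the old ones by zero-cost arcs carrying k units. From now on s and t denote the new vertices, and V is the set of all other vertices. No arc enters s or leaves t. Pass to the metric closure, replacing infinite distances by a sufficiently large number.

A *flow* is a nonnegative s–t flow of any value. It is *connected* if $d_x(U)\ge1$ for all nonempty $U\subseteq V$. The given flow is connected. An integral connected flow of value k decomposes into k walks that cover V. We write $x[A]$ for the restriction of x to the arcs inside A, and $x(A\to A')$ for the total flow on arcs from A to A′. All constants in O(·) are absolute, and all constructions take polynomial time.

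We first show that it suffices to find a cheap connected flow of value k with bounded denominators. We then build such a flow in two steps. The first loses a little connectivity, but only on sets where another cheap flow has a surplus. The second uses this surplus to repair the loss.

### 4.1 Two rounding lemmas

**Lemma 6.** Let x be a connected flow of integer value k, and let Kx be integral for a positive integer K. Then one can find an integral connected flow of value k and cost at most $(30K+1)c(x)$.

*Proof.* Close x with a zero-cost arc $(t,s)$. Attach a twin to each $v\in V$ by one unit of zero-cost flow in each direction. Split off the original vertices in the multigraph obtained by scaling by K, using (T1). We may thus assume $d_x(v)=1$ for all $v\in V$.

Let $w_v$ be the total cost of the support arcs incident with v. Then $\sum_vw_v\le2Kc(x)$. Give each arc entering $v\in V$ the new cost $w_v$, and all other arcs the new cost 0. With depots s and t, every feasible circulation has new cost at least $\sum_vw_v$, so x is optimal.

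Apply (T3). The resulting flow has value k and new cost at most $30Kc(x)$. This bounds the original cost of all its arcs incident with V. Its copies of $(s,t)$ cost at most $k\,c(s,t)\le c(x)$. ∎

The next lemma extends the duality argument of [CT26, Section 3].

**Lemma 7.** In any digraph with nonnegative costs and depot set T, let x be a circulation with $d_x(U)\ge1+\gamma$ for all nonempty depot-free sets U, where $0<\gamma\le1$. Then one can find an integral circulation F on the support of x such that:

- $d_F(U)\ge1$ for all these sets U;
- $\lfloor d_x(v)\rfloor\le d_F(v)\le\lceil d_x(v)\rceil$ for all $v\in T$;
- $c(F)\le(14/\gamma)c(x)$.

*Proof.* Let f be a cheapest fractional circulation on the support of x that satisfies the first two conditions. Take an optimal dual solution of polynomial support, with cut multipliers $y_U\ge0$, potentials a, and net degree multipliers $m_v$ (zero outside T). Put
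$$Y=\sum_Uy_U,\qquad c'(e)=\sum_{U:\,e\in\delta^-(U)}y_U .$$
Then $c(u,v)\ge c'(u,v)+a_v-a_u+m_v$, with equality on the support of f. If $m_v>0$, then $d_f(v)$ is at its lower bound. If $m_v<0$, it is at its upper bound. Hence
$$c(x)\ge(1+\gamma)Y+\sum_vm_vd_x(v)\ge(1+\gamma)Y+\sum_vm_vd_f(v)=c(f)+\gamma Y .$$

Since $c'(f)=Y$, the circulation f is optimal for c′ even without the degree bounds. Apply (T3) with costs c′ to obtain F. Whenever $m_v\ne0$, the degree $d_f(v)$ is an integer and is preserved. Therefore
$$c(F)-c(f)=c'(F)-c'(f)\le14Y.$$
The two displays give the cost bound. ∎

### 4.2 Sorting a flow along paths

Order-respecting solutions were used in [FeS07, CT26]. The following fractional version has no loss depending on the number of paths.

**Lemma 8.** Let $b\in[0,2]^V$, and let x be a flow with $d_x(U)\ge\max_{v\in U}b_v$ for all nonempty $U\subseteq V$. Let $\mathcal Q$ be a family of paths whose vertex sets partition V; one-vertex paths are allowed. Then one can find a flow $\hat x$ of the same value, with $c(\hat x)\le2c(x)+2c(\mathcal Q)$, such that:

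1. $d_{\hat x}(v)\ge b_v$ for all $v\in V$.
2. Every support arc with both ends on one path of $\mathcal Q$ goes forward along that path.
3. $d_{\hat x}(U)=d_x(U)$ whenever U is a union of vertex sets of paths of $\mathcal Q$.

Any flow with properties 1 and 2 enters each nonempty subset U of a single path with at least $\max_{v\in U}b_v$ units, because it is acyclic inside U.

*Proof.* Consider a path Q with vertex set S. Let $p_v$ be the flow entering $v\in S$ from outside S, and $q_v$ the flow leaving S from v. Replace the inside of S by the following network.

- There are two copies $S^1,S^2$ of S, each with arc capacities $x[S]$. Node $v^1$ has supply $p_v$, and node $v^2$ has demand $q_v$.
- For each v there are uncapacitated zero-cost arcs $v^1\to v^-\to v^+\to v^2$. The middle arc has lower bound $b_v$.
- For each arc $(v,w)$ of Q there is an arc $v^+\to w^-$ of capacity 2.

Copied arcs keep their costs. We check Hoffman's condition. Let X be a node set that no uncapacitated arc leaves. Its four traces on S satisfy $X^1\subseteq X^-\subseteq X^+\subseteq X^2$. Put $Z=X^+\setminus X^-$, and let j be the number of arcs of the third kind that leave X. We must show
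$$b(Z)\le 2j+x[S](\delta^+(X^1))+x[S](\delta^+(X^2))+q(X^2)-p(X^1).$$
By flow conservation on $X^1$, the right side equals
$$2j+x[S](\delta^-(X^1))+x[S](\delta^+(X^2))+q(X^2\setminus X^1)\ \ge\ 2j+d_x(X^2\setminus X^1).$$

This settles the case $Z=\emptyset$. Otherwise, $Z\subseteq X^2\setminus X^1$ gives $d_x(X^2\setminus X^1)\ge\max_{v\in Z}b_v$. If v and w are consecutive members of Z along Q, then $v^+\in X$ and $w^-\notin X$. So an arc of the third kind between them leaves X. Thus $j\ge|Z|-1$, and the condition holds.

Make this replacement for all paths at once, and shortcut the flow past all copies $S^1,S^2$. Each shortcut contains exactly one original arc not inside a part, and it joins the same two parts as that arc (treating s and t as parts). Identify $v^-$ with $v^+$. Properties 1–3 and the cost bound follow. ∎

We also need a special case of a theorem of Friggstad and Swamy [FS20]. Lemmas 7 and 8 give a short proof.

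**Lemma 9.** If x is connected and $d_x(A)\le3/2$, one can find a path with vertex set A and cost $O(c(x[A]))$.

*Proof.* Replace the outside of A by a source and a sink with zero-cost arcs. This gives a connected flow on A of value $\varphi=d_x(A)\in[1,3/2]$. Scale it to value 2, close it with a return arc, and apply Lemma 7 with γ = 1/3 and with the source and sink as depots. After shortcutting, we have two paths $Q_1,Q_2$ that partition A and cost $O(c(x[A]))$. If one is empty, we are done.

Otherwise, sort the unscaled flow along these paths with $b\equiv1$, obtaining $\hat x$. By flow integrality, $\hat x$ is a convex combination of integral flows on its support that pass through every vertex and have value 1 or 2. Those of value 1 have total weight $2-\varphi\ge\frac12$. So a cheapest such flow F of value 1 costs at most $2c(\hat x)$.

The integral flow $Z=F+Q_1+Q_2$ has value 3 and enters every nonempty $U\subseteq A$ at least twice. Indeed, either U meets both paths, or U lies in one path and F enters it.

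Order the strong components $K_1,\dots,K_m$ of $Z[A]$ topologically. Exactly three arcs cross the cut after $K_i$. At least two of them start in $K_i$, and at least two end in $K_{i+1}$. So some arc joins $K_i$ to $K_{i+1}$.

Adding at most three paths inside $Z[K_i]$ makes it Eulerian. One more path joins the chosen entry to the chosen exit. Concatenating and shortcutting gives the required path, of cost at most $5c(Z)$. ∎

### 4.3 Nearly tight sets lie on cheap paths

Put $\eta=1/24$.

**Lemma 10.** Given a connected flow x, one can find an integral circulation H on V and a family $\mathcal Q$ of paths partitioning V, of total cost $O(c(x))$, with the following property. Every nonempty $U\subseteq V$ with $d_x(U)\le1+\eta$ and $d_H(U)=0$ lies in a single path of $\mathcal Q$.

*Proof.* Write $d=d_x$, and call a nonempty set $U\subseteq V$ *tight* if $d(U)\le1+\eta$.

**A cover with bounded overlap.** The function d is half an undirected cut function. Checking the contribution of each edge gives the standard inequality
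$$d(X)+d(Y)+d(Z)\ge d(X\cap Y\cap Z)+d(X\setminus(Y\cup Z))+d(Y\setminus(X\cup Z))+d(Z\setminus(X\cup Y)).$$
Consider any family of sets with a common vertex and with $d\le1+2\eta$. Its union is the union of at most two members. Otherwise, three members of a minimal subcover would give $3(1+2\eta)\ge4$. Also, by submodularity, intersecting sets satisfy $d(X\cup Y)\le d(X)+d(Y)-1$.

Among the vertices that lie in tight sets, write $u\sim v$ if some tight set contains both. This relation is computed by minimum cuts. Let
$$A_v=\{w:v\sim u\sim w\text{ for some }u\}.$$
This is the union of all sets $U\cup U'$ where U and U′ are intersecting tight sets and $v\in U$. Each such set contains v and has $d\le1+2\eta$. Hence $d(A_v)\le1+4\eta$, and $A_v$ is a union of at most four tight sets.

Choose a maximal set I of pairwise unrelated vertices, and let $\mathcal A=\{A_v:v\in I\}$. Every tight set lies in a member of $\mathcal A$. A vertex w lies in at most four members, because $w\in A_v$ implies $v\in A_w$, and a tight set contains at most one vertex of I. Therefore $\sum_{A\in\mathcal A}c(x[A])\le4c(x)$.

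**The circulation.** For $A\in\mathcal A$, take the path $P_A$ from Lemma 9. Call an arc of $P_A$ *marked* if $x[A]$ carries at least η backward across it.

The backward arcs of $x[A]$, weighted by x/η, form a fractional cover of the marked arcs by intervals. Interval matrices are totally unimodular, so there is an integral cover of cost at most $c(x[A])/\eta$. An inclusion-minimal one covers each arc of $P_A$ at most twice.

Close each chosen backward arc into a cycle along $P_A$, and let $H_A$ be the sum of these cycles. Then $H=\sum_AH_A$ costs $O(c(x))$.

The components of $(A,H_A)$ are intervals of $P_A$, which we call the *cells* of A. Across a boundary between cells, $x[A]$ carries less than η backward. This has three consequences.

(i) *A union J of consecutive cells has $d(J)\le1+6\eta$.* Let R be the part of A to the right of J. Counting outgoing flow gives $d(J\cup R)\le d(A)+\eta\le1+5\eta$. Counting incoming flow gives $d(J)\le d(J\cup R)+\eta$.

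(ii) *If $X\subseteq A$ avoids a cell K but meets both sides of it, then $d(X)>1+6\eta$.* Let L and R be the left and right sides. At most $1+5\eta$ enters $K\cup R$, and at least $1-\eta$ of this enters K. Thus $x(L\to R)\le6\eta$. Also $x(R\to L)\le\eta$. Hence
$$d(X)\ge d(X\cap L)+d(X\cap R)-7\eta\ge2-7\eta>1+6\eta .$$

(iii) *Consecutive cells K, K′ satisfy $x(K\to K')\ge1-7\eta$.* Indeed,
$$x(K\to K')=d(K)+d(K')-d(K\cup K')-x(K'\to K)\ge2-(1+6\eta)-\eta .$$

**The paths.** Call the components of $(V,H)$ *blocks*. Draw a link $B\to B'$ between distinct blocks if both have $d\le1+6\eta$ and $x(B\to B')\ge1-7\eta$. Since $2(1-7\eta)>1+6\eta$, the links form disjoint paths and cycles.

Delete one link from each cycle, and realize each remaining link by a cheapest arc. These arcs cost at most $2c(x)$ in total. A block B can be covered by a walk with any prescribed entry and exit at cost at most $2c(H[B])$. Shortcutting gives one path for each component of the link graph, including isolated blocks. These paths form $\mathcal Q$.

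Let U be tight with $d_H(U)=0$, and choose $A\in\mathcal A$ containing it. Then U is a union of blocks, and each of these blocks is a union of cells of A. By (ii), the cells in U are consecutive.

The cells in each block $B\subseteq U$ are also consecutive. Otherwise, an arc of H inside B jumps over a cell of A that B avoids. This arc lies in a cell $K'\subseteq B$ of some $A'\in\mathcal A$. Then (i) for A′ contradicts (ii) for A, applied to $X=K'$.

So U is a sequence of consecutive intervals, each of which is a block. By (i) and (iii), consecutive blocks are linked. Hence U lies in one path of $\mathcal Q$. ∎

### 4.4 Completing the proof

Let $x_0$ be the given flow. Apply Lemma 10 to obtain H and $\mathcal Q$, and put $x=x_0+H$. Then x is a connected flow of value k and cost $O(c(x_0))$, and
$$d_x(U)\ge1+\eta\quad\text{whenever }U\text{ is not contained in a single path of }\mathcal Q.\tag{5}$$
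Fix $N=2304$, $\varepsilon=2/N$ and $\delta=1/48$. Note that $\delta\eta=\varepsilon$.

**Step 1: an almost connected flow with bounded denominators.** We construct sets $\emptyset=D_1\subseteq\dots\subseteq D_{N+1}\subseteq V$ and circulations $0=C_1\le\dots\le C_{N+1}$ such that
$$d_{x+C_j}(U)\ge1+\eta\quad\text{whenever }U\subseteq V\text{ meets }D_j.\tag{6}$$

In round $j=1,\dots,N$, shortcut the paths of $\mathcal Q$ past $D_j$, and make each vertex of $D_j$ a one-vertex path. Sort x along these paths with $b\equiv1$, obtaining $\hat x$. By property 3 of Lemma 8, $d_{\hat x}(U)\ge1$ for all nonempty $U\subseteq D_j$.

Take N−1 copies of the flow $\frac N{N-1}\hat x$, and glue them along all vertices outside $D_j$, including s and t. Make the glued vertices depots, and close the flow with a zero-cost arc $(t,s)$. Lemma 7 applies with $\gamma=1/(N-1)$. Identifying the copies again gives an integral flow $F_j$ on the support of $\hat x$, of value Nk and cost $O(c(x))$, with
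$$d_{F_j}(v)\ge N\quad(v\in V\setminus D_j),\qquad d_{F_j}(U)\ge N-1\quad(\emptyset\ne U\subseteq D_j).\tag{7}$$

Write $F_j$ as an acyclic flow plus an integral circulation Z. Put $C_{j+1}=C_j+Z$, and let $D_{j+1}$ consist of $D_j$ and the vertices on Z. At each vertex of $V\setminus D_{j+1}$, the acyclic part carries at least N. Therefore
$$d_{F_j}(U)\ge N\quad\text{whenever }U\not\subseteq D_{j+1}.\tag{8}$$

To verify (6) for j+1, it suffices to consider a set U that avoids $D_j$ and meets a cycle Γ of Z. If Γ leaves U, then $d_{x+Z}(U)\ge2$. Otherwise Γ lies in U, and so it is a cycle in the support of $\hat x$ that avoids $D_j$. By sorting, Γ does not lie in a single path of $\mathcal Q$. Neither does U, and (5) applies.

Now put $D=D_{N+1}$ and $\bar x=N^{-2}\sum_{j=1}^NF_j$. This flow has value k and cost $O(c(x))$. By (8), $d_{\bar x}(U)\ge1$ if $U\not\subseteq D$.

If $\emptyset\ne U\subseteq D$, let j be the first index with $U\subseteq D_{j+1}$. Use (8) for the rounds before j and (7) for the rounds after j. This gives
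$$d_{\bar x}(U)\ge(N-1)^2/N^2\ge1-\varepsilon .$$

**Step 2: repairing the deficit.** Apply Lemma 10 to the connected flow $\bar x/(1-\varepsilon)$, obtaining H′ and $\mathcal Q'$. Put $b_v=1+\eta$ for $v\in D$, and $b_v=1$ otherwise. By (6), Lemma 8 applies to $x+C_{N+1}$ with these demands and the paths $\mathcal Q'$.

On the support of the sorted flow, take a cheapest flow f of value k with $d_f(v)\ge b_v$ for all v. Since 24b is integral, we can choose f with 24f integral. Set
$$x^*=(1-\delta)\bar x+\delta f+H' .$$
This flow has value k and cost $O(c(x_0))$, and $1152N^2x^*$ is integral. To see that it is connected, let $\emptyset\ne U\subseteq V$.

- If H′ enters U, then $d_{x^*}(U)\ge1$.
- If $d_{\bar x}(U)>(1+\eta)(1-\varepsilon)$, then
$$d_{x^*}(U)\ge\tfrac{47}{48}\cdot\tfrac{25}{24}\cdot\tfrac{1151}{1152}>1.$$
- Otherwise U lies in a single path of $\mathcal Q'$, so $d_f(U)\ge\max_{v\in U}b_v$. If $U\not\subseteq D$, both $d_{\bar x}(U)$ and $d_f(U)$ are at least 1. If $U\subseteq D$, then
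$$d_{x^*}(U)\ge(1-\delta)(1-\varepsilon)+\delta(1+\eta)\ge1-\varepsilon+\delta\eta=1 .$$

Lemma 6 now turns $x^*$ into k covering walks of total cost $O(c(x_0))$. This proves Theorem 3. ∎
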